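\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newcommand{\ep}{\epsilon}
\newcommand{\La}{\Lambda}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\sH}{\mathsf H}
\newcommand{\TT}{\mathbb T}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\pv}{\mathrm{p.v.}\!}

\begin{document}

\title[The Osgood condition is sharp for vortex patches]{The Osgood Condition is Sharp for Slightly Supercritical Vortex Patches in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study vortex patches in the whole plane when the Biot--Savart law carries an extra Fourier multiplier $m$. Under an Osgood condition on $m$, Elgindi proved global regularity with an arbitrarily small loss in the H\"older exponent of the boundary. In Part I we remove this loss. In Part II we prove that the Osgood condition is necessary. When it fails, a single bounded patch, of any prescribed finite regularity, forms a corner in finite time. There is no wall and no force. The same construction gives finite-time singularities for a single $\alpha$-SQG patch in the plane, for all small $\alpha>0$.
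\end{abstract}
\maketitle

\section{Introduction}

This paper concerns solutions $\omega=\mathbf 1_{E(t)}$ of
\begin{equation}\label{eq}
\omega_t+u\cdot\nabla\omega=0,\qquad u=m(|D|)\nabla^\perp\Delta^{-1}\omega\qquad\text{on }\mathbb R^2 .
\end{equation}
For $m=1$ this is the Euler equation, and patch boundaries stay regular by the theorems of Chemin \cite{Ch} and Bertozzi and Constantin \cite{BeC}. Chae, Constantin and Wu \cite{CCW} showed that smooth solutions remain global when $m$ grows like $\log\log$. Elgindi \cite{E} and Dabkowski, Kiselev, Silvestre and Vicol \cite{DKSV} extended this to multipliers with
\begin{equation}\label{osg}
\int_2^\infty\frac{d\xi}{\xi\, m(\xi)\log\xi}=\infty .
\end{equation}
Elgindi also proved that under \eqref{osg} a $C^{1,\mu}$ patch remains $C^{1,\mu-\varepsilon}$ for all time. Tan, Xue and Xue \cite{TXX} gave another proof and treated $C^{n,\mu}$ patches, with the same loss.

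The known singularities of bounded patches rely on contact at the initial time. For the $\alpha$-SQG equation, $m=\xi^\alpha$, Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ} obtained blow-up for small $\alpha$ from two patches touching the wall of a half-plane; see also \cite{GP}. Miao, Tan, Xue and Xue \cite{MTXX} carried that scenario over to multipliers that violate \eqref{osg}. Jeon and Zlato\v s \cite{JZ} replaced the wall by patches that touch one another. In a different regime, G\'omez-Serrano and Pasquariello \cite{GSP} recently constructed smooth unbounded self-similar fronts that form a shallow corner when $7/4<\alpha<2$. For regular, bounded, disjoint patches in the plane, we know only of numerical evidence of blow-up \cite{CFMR,SD}.

Two questions are therefore left by \cite{E}. Does the loss of regularity really occur, and is \eqref{osg} really needed in the plane? We show that the loss does not occur (Theorem \ref{noloss}) and that \eqref{osg} is needed, already for one patch (Theorem \ref{blow}).

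Apart from $m=\xi^\alpha$, we consider positive non-decreasing $m\in C^\infty(0,\infty)$ with
\begin{equation}\tag{M}\label{M}
|m^{(j+1)}(\xi)|\le C_j\,\xi^{-j}m'(\xi)\quad(\xi>0,\ j\ge1),\qquad
\xi m'(\xi)\le \frac{C\,m(\xi)}{\log\xi}\quad(\xi\ge2).
\end{equation}
Examples are $\log^\beta(1+\xi)$ and $\log^\beta(1+\log(1+\xi^2))$ with $\beta>0$. A \emph{$C^{1,\nu}$ patch solution} is a family of bounded domains $E(t)$ whose boundaries are simple closed curves transported by $u$. We require that, on compact time intervals, their arc-length parametrizations be bounded in $C^{1,\nu}$ and satisfy a uniform chord-arc condition.

The singular solution will be found with the Leray--Schauder alternative \cite{GD}, which we recall.

\begin{lemm}\label{LS}
Let $\mathcal C$ be a closed convex subset of a Banach space, and let $U\subset\mathcal C$ be relatively open with $0\in U$. Let $\mathcal M:\overline U\to\mathcal C$ be continuous with precompact range. If $x\neq\lambda\mathcal M(x)$ for all $0<\lambda<1$ and all $x\in\overline U\setminus U$, then $\mathcal M$ has a fixed point.
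\end{lemm}

\section{Part I: Propagation of Regularity Without Loss}

\begin{thm}\label{noloss}
Suppose that $m$ satisfies \eqref{M} and $m(\xi)\le C\log(2+\xi)$. Let $n\ge1$ and $0<\mu,\nu<1$. If a $C^{1,\nu}$ patch solution on $[0,T]$ has $\partial E(0)\in C^{n,\mu}$, then $\partial E(t)$ is bounded in $C^{n,\mu}$ on $[0,T]$.

Consequently, if \eqref{osg} also holds, every $C^{n,\mu}$ patch remains $C^{n,\mu}$ for all time.
\end{thm}

The last sentence uses \cite[Theorem 3.1]{E}; see also \cite{TXX}. That theorem assumes that $m$ is positive and non-decreasing, that $m(\xi_1\xi_2)\le C(m(\xi_1)+m(\xi_2))$, that $m(\xi)\le C\log(2+\xi)$, and that \eqref{osg} holds. It concludes that a $C^{1,\mu}$ patch generates a global $C^{1,\nu}$ patch solution for every $\nu<\mu$. Its second hypothesis holds here, because \eqref{M} gives
\begin{equation}\label{slow}
m(\xi')\le m(\xi)\,(\log\xi'/\log\xi)^C,\qquad 2\le\xi\le\xi'.
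\end{equation}

\subsection{The Kernel}
Identify $\mathbb R^2$ with $\mathbb C$ and orient $\partial E$ counterclockwise. Then
\begin{equation}\label{BS}
u(x)=\int_EG(|x-y|)\frac{(x-y)^\perp}{|x-y|^2}\,dy=\oint_{\partial E}\Phi(|x-y|)\,dy,\qquad \Phi'(r)=-\frac{G(r)}r .
\end{equation}
Adding a constant to $\Phi$ does not change $u$. For $m=\xi^\alpha$, $G$ is a positive multiple of $r^{-\alpha}$. Under \eqref{M} we have the formula \cite[Lemma 1]{MTXX}
\[
2\pi G(r)=m(0+)+\int_0^\infty J_0(r\xi)\,m'(\xi)\,d\xi ,
\]
where $J_0$ is the Bessel function.

\begin{lemm}\label{ker}
Assume \eqref{M}. Then $G\in C^\infty(0,\infty)$, and for $0<r\le1/2$ and $j\ge1$,
\[
|2\pi G(r)-m(1/r)|+r^j|G^{(j)}(r)|\le C_j\frac{m(1/r)}{\log(1/r)},\qquad \int_r^1|G'|\le Cm(1/r).
\]
\end{lemm}

\begin{proof}
Decompose $m'$ dyadically. Where $r\xi\le1$, use the Taylor expansion $J_0(x)=1+O(x^2)$. Where $r\xi\ge1$, each piece is the planar Fourier transform of a smooth function on an annulus, and we integrate by parts using \eqref{M}. This bounds the left side of the first inequality by $C_jI(r)$, where
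\[
I(r)=\int_0^\infty\min\{(r\xi)^2,(r\xi)^{-2}\}\,m'(\xi)\,d\xi .
\]
By \eqref{M} and \eqref{slow}, $I(r)\le Cm(1/r)/\log(1/r)$. By Fubini's theorem,
\[
\int_r^1I(\varrho)\frac{d\varrho}\varrho\le C\int_0^\infty\min\{1,(r\xi)^{-2}\}\,m'(\xi)\,d\xi\le Cm(1/r).\qedhere
\]
\end{proof}

Below, $G_*$ denotes a majorant with $r^j|G^{(j)}(r)|\le C_jG_*(r)$ for $j\ge0$ and bounded $r$. It is a power of $\log(2+1/r)$ under \eqref{M}, and it is $r^{-\alpha}$ for $m=\xi^\alpha$. In the second case we always assume $\nu>\alpha$. Thus $G_*(h)h^{\nu-1}$ is integrable at $0$.

\subsection{The Equation for the Tangent Angle}
We use the variables of Hou, Lowengrub and Shelley \cite{HLS}. Kiselev and Luo \cite{KL} used the arc-length formulation to exhibit the dispersive structure of $\alpha$-SQG patches.

Parametrize $\partial E(t)$ by $z(s,t)$, $s\in\TT=\mathbb R/2\pi\mathbb Z$, with $z_s=\ell(t)e^{i\theta}$. Put
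\[
Z=z(s+h)-z(s),\qquad \delta_h=\theta(s+h)-\theta(s),\qquad Q_h=\frac{Z}{hz_s(s)}=\int_0^1e^{i\delta_{\lambda h}}\,d\lambda .
\]
The chord-arc condition says that $|Q_h|\ge c$ for $|h|\le\pi$. Differentiating \eqref{BS} along the curve gives
\begin{equation}\label{A}
A:=\frac{\partial_s[u(z)]}{z_s}=\pv\int_{-\pi}^{\pi}G(|Z|)\re\Big(\frac{z_s(s)}Z\Big)e^{i\delta_h}\,dh .
\end{equation}

\begin{lemm}\label{quad}
We have
\[
A=\int_{-\pi}^\pi\big(iG(\ell|h|)\,\delta_h+\Gamma_h\big)\frac{dh}h .
\]
Here $\Gamma_h$ is a finite sum of averages, over $\lambda,\lambda'\in[0,1]$, of terms
\[
\delta_{\lambda h}\,\delta_{\lambda'h}\,\Psi_h(\ell,Q_h,\delta_h,\delta_{\lambda h},\delta_{\lambda'h}),
\]
where $\Psi_h$ is smooth and each of its derivatives is $O(G_*(|h|))$.
\end{lemm}

\begin{proof}
The odd term $G(\ell|h|)/h$ has principal value zero, so we may take
\[
\Gamma_h=G(\ell|h||Q_h|)\re(1/Q_h)\,e^{i\delta_h}-G(\ell|h|)(1+i\delta_h).
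\]
Regard this as a function of $(Q,\delta)$, cut off near $Q=0$. It vanishes at $(1,0)$, and so do its derivatives in $\im Q$ and in $\delta$. By Taylor's formula it is a combination, with smooth coefficients, of $\re Q-1$, $(\im Q)^2$, $\delta\im Q$ and $\delta^2$. Finally, $\re Q_h-1=-2\int_0^1\sin^2(\delta_{\lambda h}/2)\,d\lambda$ and $\im Q_h=\int_0^1\sin\delta_{\lambda h}\,d\lambda$.
\end{proof}

In particular $A$ is continuous, so $u$ is $C^1$ along the curve. Transport of the boundary means that $z_t=u(z)-bz_s$ for some real function $b$. Differentiating in $s$, and writing $\langle\cdot\rangle$ for the mean over $\TT$, we get
\begin{equation}\label{th}
\theta_t+b\theta_s=\im A,\qquad b_s=\re A-\langle\re A\rangle,\qquad \dot\ell=\ell\,\langle\re A\rangle .
\end{equation}
The value $b(0,t)$ may be chosen freely. Conversely, a solution of \eqref{th} that describes simple closed curves gives a patch solution once $z(0,t)$ is moved with velocity $u-bz_s$.

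Fix an even smooth cutoff $\chi$, equal to $1$ on $[-\frac18,\frac18]$ and supported in $[-\frac14,\frac14]$. For a positive function $r(s)$, define
\begin{equation}\label{T}
\cT g(s)=\pv\int\chi\Big(\frac h{r(s)}\Big)G(\ell|h|)\,g(s+h)\,\frac{dh}h .
\end{equation}
In Part I we take $r\equiv1$ and $b(0,t)=0$.

\subsection{Proof of Theorem \ref{noloss}}
We may assume $\nu<\mu$. Put $\beta=n-1+\mu$ and $g=\theta-s$. Let $\Pi_j$ be the Littlewood--Paley projection onto \emph{positive} frequencies of size $2^j$. For an integer $N$ and real $f$, set
\[
a_j=2^{\nu j+(\beta-\nu)\min(j,N)},\qquad \|f\|_N=\|f\|_\infty+\sup_{j\ge0}a_j\|\Pi_jf\|_\infty .
\]
This norm is equivalent to the $C^\nu$ norm, so $\|g(t)\|_N$ is finite. The usual paraproduct proofs of the product, composition and commutator estimates \cite[Chapter 2]{BCD} use only that $2^\nu\le a_{j+1}/a_j\le2^\beta$. Hence, uniformly in $N$,
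\begin{gather*}
\|f_1f_2\|_N\lesssim\|f_1\|_\infty\|f_2\|_N+\|f_1\|_N\|f_2\|_\infty,\qquad \|\Psi(f)\|_N\le C(\Psi,\|f\|_\infty)(1+\|f\|_N),\\
a_j\|[\Pi_j,b]g_s\|_\infty\lesssim\|b_s\|_\infty\|g\|_N+\|b_s\|_N\|g\|_\infty .
\end{gather*}
Since $|\delta_{\lambda h}|\le C|h|^\nu$, Lemma \ref{quad} gives $\|\Gamma_h\|_N\le CG_*(|h|)|h|^\nu(1+\|g\|_N)$. Therefore $R=A-i\cT g$ satisfies $\|R\|_\infty\le C$ and $\|R\|_N\le C(1+\|g\|_N)$. The same bounds hold for $b_s=\re R-\langle\re R\rangle$, and
\[
g_t+bg_s-\cT g=\im R-b .
\]

The operator $\cT$ has symbol $id(\xi)$, where $d(\xi)=2\int_0^\infty\chi(h)G(\ell h)\sin(h\xi)\,dh/h$ is real. For $p\ge1$,
\[
(\xi\partial_\xi)^pd=2\int_0^\infty f_p(h)\sin(h\xi)\frac{dh}h,\qquad f_p=(-h\partial_h)^p[\chi(h)G(\ell h)] .
\]
By Lemma \ref{ker} and $m(\xi)\le C\log(2+\xi)$, both $f_p$ and $hf_p'$ are bounded. Splitting the integral at $h=1/\xi$ and integrating by parts shows that $(\xi\partial_\xi)^pd$ is bounded. It follows that $\|(\cT-id(2^j))\Pi_jg\|_\infty\le C\|\Pi_jg\|_\infty$, and so
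\[
a_j\big\|\big(\partial_t+b\partial_s-id(2^j)\big)\Pi_jg\big\|_\infty\le C(1+\|g\|_N).
\]
The large coefficient $d(2^j)$ changes only the phase of $\Pi_jg$. Integrating along the characteristics of $b$ and using Gronwall's lemma, we get $\|g(t)\|_N\le C(1+\|g(0)\|_{C^\beta})$ on $[0,T]$, with $C$ independent of $N$. Letting $N\to\infty$ bounds $g$ in $B^\beta_{\infty,\infty}=C^\beta$. \qed

\subsection{Uniqueness}
\begin{lemm}\label{uniq}
Assume \eqref{M}, or $m=\xi^\alpha$ with $\alpha<\nu<1$. Two $C^{1,\nu}$ patch solutions with the same initial datum coincide as long as one of them has bounded curvature.
\end{lemm}

\begin{proof}
Index the solutions by $1$ and $2$, with $\partial_s\theta_1$ bounded, and put $e=\|\theta_1-\theta_2\|_{L^2}+|\ell_1-\ell_2|$. Lemma \ref{quad} bounds the difference of the two functions $\Gamma_h$ in $L^2$ by $CG_*(|h|)|h|^\nu e$. Hence $\|R_1-R_2\|_{L^2}$, $\|b_1-b_2\|_\infty$ and $|\dot\ell_1-\dot\ell_2|$ are at most $Ce$. Since $\theta_1$ is Lipschitz, it follows that
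\[
\|(\partial_t+b_2\partial_s-\cT_2)(\theta_1-\theta_2)\|_{L^2}\le Ce .
\]
As $b_2$ is Lipschitz and $\cT_2$ is skew-adjoint, the $L^2$ energy estimate gives $e\equiv0$. The motion of the point $s=0$ is then the same for both solutions.
\end{proof}

\section{Part II: The Formation of a Corner}

\begin{thm}\label{blow}
Let $k\ge3$ be an integer. There is $\alpha_k>0$ with the following property. Suppose that either
\begin{itemize}
\item[(A)] $m$ satisfies \eqref{M} and $\displaystyle\int_2^\infty\frac{d\xi}{\xi m(\xi)\log\xi}<\infty$, or
\item[(B)] $m(\xi)=\xi^\alpha$ with $0<\alpha<\alpha_k$.
\end{itemize}
Then there are $T<\infty$ and a patch solution of \eqref{eq} on $[0,T)$, consisting of one bounded simply connected patch whose boundary is bounded in $H^{k+1}$ on compact subintervals, such that:
\begin{enumerate}
\item The maximal curvature $\mathcal K(t)$ tends to infinity as $t\to T$. More precisely,
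\[
\int_{\mathcal K(t)}^\infty\frac{d\xi}{\xi m(\xi)\log\xi}\asymp T-t\ \text{ in case (A)},\qquad \mathcal K(t)\asymp(T-t)^{-1/\alpha}\ \text{ in case (B)}.
\]
\item $\partial E(t)$ converges uniformly to a simple closed curve that is locally $H^{k+1}$ away from one point. Near that point the curve consists of two arcs whose tangents stay within $1/100$ of two perpendicular directions.
\item There is no $C^{1,\nu}$ patch solution on $[0,T]$ with the same initial datum. Here $\nu>0$ is arbitrary in case (A), and $\nu>\alpha$ in case (B).
\end{enumerate}
\end{thm}

Taking $k\ge n+1$ and using Theorem \ref{noloss}, we obtain an exact criterion.

\begin{coro}
Suppose that $m$ satisfies \eqref{M} and $m(\xi)\le C\log(2+\xi)$. Let $n\ge1$ and $0<\mu<1$. Then every $C^{n,\mu}$ patch in the plane remains $C^{n,\mu}$ for all time if and only if \eqref{osg} holds.
\end{coro}

\emph{Remarks.}

(1) For $m=\log^\beta(1+\log(1+\xi^2))$, all patches are globally regular when $\beta\le1$, and some patch forms a corner when $\beta>1$.

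(2) The datum depends on $k$. We do not prove that it can be taken $C^\infty$, and we do not compute $\alpha_k$.

(3) Our results concern patches only. We do not decide whether \eqref{osg} is necessary for the global regularity of H\"older continuous vorticities.

\subsection{A Statement About Kernels}
Let $G$ be smooth and positive on $(0,10]$, with $G(10)=1$. Suppose that for $0<h\le\varrho\le10$ and $j\ge1$,
\begin{equation}\tag{G}\label{G}
\varrho^j|G^{(j)}(\varrho)|\le C_jG(\varrho),\qquad \int_\varrho^{10}|G'|\le C_0G(\varrho),\qquad G(h)\le C_0\Big(\frac\varrho h\Big)^{1/4}G(\varrho).
\end{equation}
Put
\[
\Phi(\varrho)=1+\int_\varrho^{10}G(h)\frac{dh}h,\qquad \sH(\varrho)=\int_0^\varrho\frac{dh}{h\Phi(h)} .
\]

\begin{prop}\label{main}
Fix $k\ge3$, $0<\gamma\le\frac12$ and the constants in \eqref{G}. There is $\eta>0$, depending only on these, with the following property. Suppose that $\sH$ is finite and
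\begin{equation}\label{S}
\limsup_{\varrho\to0}\ \frac{G(\varrho)}{\Phi(\varrho)}\big(1+\sH(\varrho)\Phi(\varrho)\big)^\gamma<\eta^3 .
\end{equation}
Define $\ep(t)$ by $\sH(\ep(t))=\eta t$. Then \eqref{BS} has a patch solution on some interval $(0,\tau]$, of diameter less than $5$ and bounded in $H^{k+1}$ on compact subintervals. Its maximal curvature is comparable to $1/\ep(t)$. As $t\to0$, its boundary converges to a curve as in Theorem \ref{blow}(2).
\end{prop}

\subsection{Proof of Theorem \ref{blow}}
Dilating space replaces $G$ by $G(c\,\cdot)$, and rescaling time multiplies $G$ by a constant.

In case (A), Lemma \ref{ker} and \eqref{slow} give \eqref{G} after such a normalization. As $\varrho\to0$, they also give
\[
\Phi(\varrho)\asymp m(1/\varrho)\log(1/\varrho)\le C\log^C(1/\varrho),\qquad G/\Phi\asymp1/\log(1/\varrho).
\]
Thus $\sH(\varrho)$ is finite and comparable to $\int_{1/\varrho}^\infty d\xi/(\xi m\log\xi)$. For small $\gamma$, the limit in \eqref{S} is zero.

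In case (B), $G=(10/\varrho)^\alpha$ satisfies \eqref{G} uniformly for $\alpha\le1/4$. Here $G/\Phi\to\alpha$ and $\sH\Phi\to1/\alpha$. With $\gamma=1/2$, the limit in \eqref{S} is $\sqrt{\alpha+\alpha^2}$, which is less than $\eta^3$ for small $\alpha$.

So Proposition \ref{main} applies in both cases. A reflection reverses the orientation in \eqref{BS}, so the mirror image of $E(\tau-t)$ is again a solution. It satisfies (1) and (2) with $T=\tau$, and (3) follows from Lemma \ref{uniq}. \qed

\section{Main Ideas in the Proof of Proposition \ref{main}}

This section is only a guide. The proofs are in Sections \ref{tools}--\ref{end}.

\emph{Step 1.} At distance $\varrho$ from a right-angle corner, the patch generates the strain $\Phi(\varrho)(x_1,-x_2)$, up to gradients of the smaller size $G(\varrho)$. This is the mechanism of Bahouri and Chemin \cite{BC} and of Kiselev and \v Sver\'ak \cite{KS}.

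\emph{Step 2.} The strain preserves hyperbolas. We therefore round the corner by a hyperbola of size $\ep(t)$, which we let grow at a small fraction of the strain rate. Denisov \cite{De} used a related geometry for Euler patches driven by an external field. Since $\sH$ is finite, $\ep$ can leave zero in finite time.

\emph{Step 3.} Particles move along the curve, in through one side of the corner and out through the other. Perturbations of the angle decay on the outgoing side and grow on the incoming side. As in the Lyapunov--Perron method, we solve for the first kind forward in time and for the second kind backward in time. This selection takes the place of the wall.

\emph{Step 4.} The operator $\cT$ is unbounded but nearly skew-adjoint. We control derivatives by energy estimates on intervals whose length is proportional to the distance from the corner.

\emph{Step 5.} Tilting the sides at large scales tilts the strain at all smaller scales. Because of rotation invariance this effect is exactly as strong as the damping, so the energy estimates do not close by themselves. We control it by a maximum principle, with a barrier that depends on $t\Phi$.

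\section{Some Basic Tools}\label{tools}

From now on, $c$ and $C$ depend only on $k$, $\gamma$ and the constants in \eqref{G}. We choose large constants $K,M_0,M_k,M,M'$ in this order, then a small $\eta$, then a small $s_1$, and finally a small $\tau$. Only $s_1$ and $\tau$ depend on $G$ in any further way. Constants $C_K$ may depend on $K$. Constants $C_*$ may depend on everything up to $s_1$, but not on $\tau$. We always assume $M\le M'$ and $(M')^2\eta\le1$.

For $0<h\le\varrho\le5$, \eqref{G} implies
\begin{equation}\label{Gc}
\begin{gathered}
c\le G(\varrho)\le C\min\{G(h),\Phi(\varrho)\},\qquad \Phi(h)-\Phi(\varrho)\le CG(\varrho)(\varrho/h)^{1/4},\\
\int_0^\varrho G\le C\varrho\, G(\varrho),\qquad\int_0^\varrho\Phi\le C\varrho\,\Phi(\varrho).
\end{gathered}
\end{equation}

\subsection{The Profile}
Parametrize the hyperbola $\{x_1x_2=\frac12,\ x_1>0\}$ by arc length $S$, measured from the vertex, with $x_1$ increasing. Let $\Theta(S)\in(-\frac\pi2,0)$ be the tangent angle and $P(S)$ the distance to the origin. Differentiating $x_1-ix_2=Pe^{i\Theta}$ gives
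\begin{equation}\label{hyp}
P'=\cos2\Theta,\qquad P\Theta'=-\sin2\Theta=P^{-2},\qquad P(0)=1 .
\end{equation}
Since $|P'|\le1$ and $(P^2/2)''\ge1$, we have $\sqrt{1+S^2}\le P\le1+|S|$. Also $|\Theta^{(j)}|\le C_j(1+|S|)^{-2-j}$ for $j\ge1$.

Fix a convex closed curve of length $2\pi$ that is smooth except for one corner, at $s=0$. We take its tangent angle $\theta_*$ to be $-\pi/2$ on $[-1,0)$ and $0$ on $(0,1]$. Fix a cutoff $\psi$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. Put
\[
\bar\theta(s,t)=\theta_*(s)+\psi(s)\big(\Theta(s/\ep)-\Theta(\pm\infty)\big)\quad\text{for }0<\pm s\le\pi,\qquad \ep=\ep(t).
\]
Thus $\bar\theta=\Theta(s/\ep)$ for $|s|\le1$.

\subsection{Local Norms}
Let $\varsigma(s)$ be smooth and periodic, equal to $s^2$ on $[-1,1]$ and between $1$ and $2$ elsewhere, with $|\varsigma'|\le2\sqrt\varsigma$. Set
\[
r=\sqrt{\ep^2+\varsigma(s)},\qquad q=\ep/r,\qquad \La=\Phi(r),\qquad Y=(1+t\La)^{-\gamma}.
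\]
Then $|r_s|\le1$ and $r_t=q\dot\ep$. Since $\dot\ep=\eta\ep\Phi(\ep)$, \eqref{Gc} gives
\begin{equation}\label{edot}
0\le\dot\ep/r\le\eta\big(\La q+CG(r)\big).
\end{equation}
Since $\eta t\le\sH(r)$, \eqref{S} lets us choose $s_1\le1/10$ such that, whenever $\ep\le s_1$,
\begin{equation}\label{small}
G(r)\le\eta^2\La Y\qquad\text{for }|s|\le2s_1 .
\end{equation}

We use the scale-invariant norms
\[
\|f\|_{j,s}^2=\sum_{i\le j}\int_{|s'-s|\le r(s)/4}|r^i\partial_s^if|^2\,\frac{ds'}r,\qquad [f]=\sup_{s,t}\|f\|_{0,s}.
\]
We write $f=O_k(g)$ if $\|f\|_{k,s}\le Cg(s)$. After rescaling each interval, the Sobolev, interpolation, product and composition inequalities hold with uniform constants. We have
\begin{equation}\label{prof}
\bar\theta_t=O_k(q\dot\ep/r),\qquad r\La_s=O_k(G(r)),\qquad r\bar\theta_s=O_k(q^2)\ \text{ for }|s|\le 2s_1 .
\end{equation}

From now on $\cT$ is defined by \eqref{T} with this function $r$. The following facts are read off from its kernel, using \eqref{Gc}.
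\begin{itemize}
\item[(T1)] $|\cT f|\le CG(r)\sup|rf_s|$.
\item[(T2)] If $|r\zeta_s|+|\zeta|\le C$, then $|\int\zeta f\,\cT f\,ds/r|\le C\int G(r)f^2\,ds/r$. The last integral is taken over the points within $r/2$ of the support of $\zeta$.
\item[(T3)] If $\varphi>0$ and $|r\varphi_s|\le C_K\varphi$, then $\|\varphi\cT(f/\varphi)-\cT f\|_{0,s}\le C_KG(r)[f]$. Also $\|r^k[\partial_s^k,\cT]f\|_{0,s}\le CG(r)\sup_{s'}\|f\|_{k-1,s'}$.
\end{itemize}
Indeed, symmetrizing in (T2), or commuting in (T3), replaces $G(\ell|h|)/h$ by a kernel of size $G(|h|)/r$ supported in $|h|\lesssim r$.

\subsection{The Barrier}
For $X\ge0$, put $W(X)=2-(1+X)^{-\gamma}$ and $W_\pm=W\mp\frac12W'$. Direct computation gives
\begin{equation}\label{W1}
W_\pm\ge\tfrac34,\quad 0\le2-W_\pm\le2(1+X)^{-\gamma},\quad 0<W_\pm'\le(1+X)^{-1-\gamma},\quad W_-'\le\tfrac12 .
\end{equation}
For either sign,
\begin{equation}\label{W2}
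\pm W_\pm'+2W_\pm-\frac1X\int_0^X(W_++W_-)=-\frac{W''}2+2\Big(W-\frac1X\int_0^XW\Big)\ge c\,(1+X)^{-\gamma}.
\end{equation}
The inequality holds because the middle expression is continuous and positive on $[0,\infty)$, and is asymptotic to $\frac{2\gamma}{1-\gamma}X^{-\gamma}$ at infinity. Our barrier is
\[
w=\eta W_\pm(t\La)+M'\eta q\qquad\text{for }\ep\le\pm s\le1 .
\]

\subsection{The Fixed Point Problem}
We work on $[t_0,\tau]$ with $t_0>0$. All the constants named above are independent of $t_0$. Define the weight
\[
\varpi=\exp\big(K\psi(s)\arctan(s/\ep)\big).
\]
Let $\chi_++\chi_-=1$ be a smooth partition of unity on $\TT$, independent of $t$ for $|s|\ge1$. For $|s|\le1$ we take $\chi_+=\chi_0(Ks/\ep)$, where $\chi_0$ increases from $0$ to $1$ on $[-1,1]$.

The unknown is a triple of continuous functions $x=(v_+,v_-,\ell-1)$, with $\ell=\ell(t)$, measured in the supremum norm. We write $v=v_++v_-$. Let $\mathcal C$ be the closed convex set defined by
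\[
N_j:=\sum_\pm[\varpi^{\mp1}r^j\partial_s^jv_\pm]\le M_j\eta\quad(j=0,k),\qquad|\ell-1|\le\tfrac12 .
\]
Choose $M\ge1$ so that, on $\mathcal C$,
\begin{equation}\label{Mb}
\sum_\pm\big(\|v_\pm\|_{k,s}+|v_\pm|+r|\partial_sv_\pm|\big)\le M\eta .
\end{equation}
Let $U\subset\mathcal C$ be the relatively open set on which $|v|<w$ for all $\ep\le|s|\le1$ and $t_0\le t\le\tau$.

To $x\in\overline U$ we attach closed curves. Fix real smooth functions $\psi_1,\psi_2$, supported in $|s|>1$, such that the two numbers $\int e^{i\theta_*}\psi_j\,ds$ are linearly independent over $\mathbb R$. Since $\bar\theta+v-\theta_*$ is small in $L^1$, the implicit function theorem gives $a_j(t)=O(M\eta+\ep)$ such that
\[
\theta=\bar\theta+v+a_1\psi_1+a_2\psi_2\qquad\text{satisfies}\qquad\int_\TT e^{i\theta}\,ds=0 .
\]
The curve $z_s=\ell e^{i\theta}$ satisfies a uniform chord-arc condition. Indeed, for $|s|\le1$ its tangents lie in a sector of opening less than $3\pi/4$, and all other chords are small relative perturbations of those of the reference curve. Define $A$ by \eqref{A}, and set
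\begin{gather*}
b=\ep\Phi(\ep)+\int_0^s\big(\re A-\langle\re A\rangle\big)\,ds',\qquad \cL=\partial_t+b\partial_s,\\
F=\im A-\cT v-\bar\theta_t-b\,\partial_s(\theta-v).
\end{gather*}
We wish to solve $(\cL-\cT)v=F$. To this end, define $\mathcal M(x)=(\tilde v_+,\tilde v_-,\tilde\ell-1)$ by
\begin{equation}\label{map}
\begin{gathered}
(\cL-\cT\pm2\La)\tilde v_\pm=\chi_\pm\mathcal S,\qquad\mathcal S=F+2\La(v_+-v_-),\\
\tilde v_+(t_0)=0,\qquad\tilde v_-(\tau)=0,\qquad\tilde\ell(t)=1+\int_{t_0}^t\ell\,\langle\re A\rangle\,dt' .
\end{gathered}
\end{equation}

\section{The Strain Near the Corner}

Throughout this section and the next, $x\in\overline U$.

\begin{lemm}\label{strain}
We have $A=i\cT v+e^{-2i\theta}B+O_k(G(r))$, where $r^j|\partial_s^jB|\le CG(r)$ for $1\le j\le k$. Moreover, for each $(s,t)$ there are real functions $\phi_\pm$ such that
\begin{equation}\label{B}
B=\frac12\sum_\pm\int_0^\La e^{2i\phi_\pm(p)}\,dp+O(G(r)),\qquad|\phi_\pm(p)|\le\eta W_\pm(tp).
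\end{equation}
\end{lemm}

\begin{proof}
Split \eqref{A} with the cutoff $\chi=\chi(h/r(s))$.

\emph{The near part.} We apply Lemma \ref{quad} with $G_*=G$. On the intervals in question, $\|\delta_{\lambda h}\|_{k,s}\le C$ and $|\delta_{\lambda h}|\le C|h|/r$. The product inequality gives $\|\Gamma_h\|_{k,s}\le CG(|h|)|h|/r$, so $\int\chi\Gamma_h\,dh/h=O_k(G(r))$. The function $\theta-v$ is smooth at scale $r$, so its increments also contribute $O_k(G(r))$. What remains is $i\cT v$.

\emph{The far part.} This equals $e^{-2i\theta}B+B_0$, where, with $s$ fixed,
\[
B=\frac12\int(1-\chi)\,G(|Z|)\frac{dZ}{\overline Z},\qquad B_0=\frac12\int(1-\chi)\,G(|Z|)\frac{dZ}Z .
\]
Integrate in the variable $s'=s+h$, so that derivatives in $s$ fall only on $z(s)$ and on the cutoff. For $1\le j\le k$ we have $|\partial_s^jz|\le Cr^{1-j}$. Hence $r^j\partial_s^jB$ and $r^j\partial_s^jB_0$ are bounded by
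\[
C\int_{r/8}^\pi G(h)\frac{r}{h^2}\,dh\le CG(r).
\]
It remains to prove \eqref{B} and $|B_0|\le CG(r)$. Both are trivial if $r\ge c$, so we assume that $r$ is small.

Up to an error $O(G(r))$, we may restrict the integrals to the two arcs $C'r\le\pm s'\le1$, where $C'$ is a large fixed constant. Write $Z=Re^{i\varphi}$ on the arc $s'>0$ and $Z=iRe^{i\varphi}$ on the arc $s'<0$. Since $\int_{-1}^1|\bar\theta-\theta_*|\le C\ep$, on both arcs
\begin{equation}\label{chord}
Re^{i\varphi}=\ell\int_\ep^{|s'|}e^{iv(\pm\xi)}\,d\xi+O(r).
\end{equation}
So $\varphi$ is small, and $R\asymp|s'|$ increases with $|s'|$. Orienting both arcs outward, we find, up to $O(G(r))$,
\[
B=\frac12\sum_\pm\int G(R)e^{2i\varphi}\Big(\frac{dR}R+i\,d\varphi\Big),\qquad B_0=\frac12\sum_\pm\pm\int G(R)\Big(\frac{dR}R+i\,d\varphi\Big).
\]
The terms with $d\varphi$ are $O(G(r))$, by integration by parts and the second condition in \eqref{G}. On each arc $\int G\,dR/R=\La+O(G(r))$. This proves the bound on $B_0$.

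For $B$, change variables to $p=\Phi(R)$ and put $w_0=\eta W_\pm(tp)$. The bound $|v|\le w$, together with \eqref{W1} and $\La(\pm\xi)\le\Phi(\xi)$, gives
\[
(|v(\pm\xi)|-w_0)_+\le\ep/\xi+t(1+tp)^{-1-\gamma}(\Phi(\xi)-p)_+ .
\]
Multiply \eqref{chord} by $e^{-iw_0}$ and take imaginary parts, and then do the same with $e^{iw_0}$. Using \eqref{Gc}, we obtain
\[
(|\varphi|-w_0)_+\le\frac CR\Big(r+\int_\ep^{|s'|}(|v(\pm\xi)|-w_0)_+\,d\xi\Big)\le C\Big(\frac rR\Big)^{1/2}+CG(R)\,t(1+tp)^{-1-\gamma}.
\]
The integral of the right side against $|dp|=G(R)\,dR/R$ is at most $CG(r)$. We may therefore let $\phi_\pm$ be $\varphi$ truncated to $[-w_0,w_0]$, and extend it by zero to the rest of $[0,\La]$.
\end{proof}

Put $V(s)=\int_0^s\La\,(\cos2\theta-\cos2\bar\theta)\,ds'$.

\begin{lemm}\label{cons}
Everywhere, $b_s=O_k(\La)$, $|b|\le Cr\La$ and $F=O_k(\La)$. Also $|\langle\re A\rangle|\le C$. For $|s|\le s_1$,
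\begin{gather}
\tfrac12r\La\le b\le\tfrac32r\La,\qquad|b_s-\cL r/r|\le C\La(q+M\eta),\label{bb}\\
F=-2\La v\cos2\bar\theta-\bar\theta_sV+O_k(\eta\La).\label{F1}
\end{gather}
For $\ep\le\pm s\le s_1$,
\begin{equation}\label{F2}
F=\pm\im(e^{-2iv}B)+O\big(M\eta\La q+G(r)\big).
\end{equation}
\end{lemm}

\begin{proof}
The global bounds follow from Lemma \ref{strain}, \eqref{Gc}, \eqref{edot} and \eqref{prof}, because $\cT v$ is real.

Let $|s|\le s_1$. By \eqref{B} and \eqref{small}, $B=\La+O_k(\eta\La)$. The constant here does not depend on $K$, $M$ or $M'$; this is the purpose of the barrier. Hence $b_s=\La\cos2\theta+O_k(\eta\La)$. The function $\bar b=\La\ep P(s/\ep)$ satisfies $\bar b(0)=b(0)$ and $\bar b_s=\La\cos2\bar\theta+O_k(G(r))$. Therefore
\[
b=\bar b+V+O_k(\eta\La r),\qquad |V|\le CM\eta\La r .
\]
Now $1\le\bar b/(r\La)\le\min(\sqrt2,1+q)$, and both $\cos2\bar\theta$ and $r_s$ equal $\operatorname{sgn}s+O(q)$. With \eqref{edot}, this gives \eqref{bb}.

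By Lemma \ref{strain},
\[
F=\im(e^{-2i\theta}B)-b\bar\theta_s-\bar\theta_t+O_k(G(r)),
\]
and $\bar b\,\bar\theta_s=-\La\sin2\bar\theta$ by \eqref{hyp}. So $F=-\La(\sin2\theta-\sin2\bar\theta)-\bar\theta_sV+O_k(\eta\La)$. Since $(M\eta)^2\le\eta$, linearizing in $v$ gives \eqref{F1}.

For \eqref{F2}, write $e^{-2i\theta}=\pm e^{-2iv}+(e^{-2i\bar\theta}\mp1)e^{-2iv}$ and note that $e^{-2i\bar\theta}\mp1=O(q^2)$. The second summand contributes $-\La\sin2\bar\theta+O(M\eta\La q^2)$ to $F$. Up to an error of the same size, this cancels $-b\bar\theta_s$. The term $\bar\theta_t$ is covered by \eqref{edot} and \eqref{prof}.
\end{proof}

\section{The Energy Estimates}

For fixed $t_0$, the function $r$ is bounded below, $b$ is bounded in $H^{k+1}$, and $\mathcal S$ is bounded in $H^k$. By (T2) and (T3), the usual mollification argument gives unique solutions $\tilde v_\pm\in C([t_0,\tau];H^k)$ of the linear problems \eqref{map}. It also justifies the energy identity below. Write $[f]_{\rm near}=[f\mathbf 1_{|s|\le s_1}]$.

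\begin{lemm}\label{energy}
There is $s_2=cs_1$ with the following property. Let $(\cL-\cT\pm\sigma)g=f$, with $g(t_0)=0$ for the upper sign and $g(\tau)=0$ for the lower sign. Suppose that $|\sigma|\le C_*\La$ everywhere and that $\sigma\ge\La(\frac32+\frac K4q)$ for $|s|\le s_1$. Put $\mathcal R=C_*\sqrt\tau\,([g]+[f/\La])$. Then
\[
[g]\le C\Big[\frac f{\La\sqrt{1+Kq}}\Big]_{\rm near}+\mathcal R,\qquad\text{and}\qquad\|g\|_{0,s}\le\mathcal R\quad\text{for }|s|\ge s_2 .
\]
\end{lemm}

\begin{proof}
We treat the upper sign; the other is identical with time reversed. Let $d(s,s_0)$ be the distance in the metric $ds/r$. For a large fixed $L$, put
\[
\zeta=(1-d(s,s_0)/L)_+^2,\qquad\mathcal E(s_0,t)=\int\zeta g^2\frac{ds}r,\qquad\mathcal E^*=\sup_{s_0,t}\mathcal E .
\]
Then $c[g]^2\le\mathcal E^*\le CL[g]^2$. Covering the set $\{d\le L+1\}$ by three balls of radius $L/2$ shows that $\int_{d\le L+1}g^2\,ds/r\le12\,\mathcal E^*$. We have
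\[
\partial_t\mathcal E=\int\Big(g^2\cL\zeta+\zeta g^2\Big(b_s-\frac{\cL r}r-2\sigma\Big)+2\zeta g(\cT g+f)\Big)\frac{ds}r .
\]
Let $s_2=e^{-L-3}s_1$, and take $\tau$ so small that $\ep\le s_2$.

Suppose that $|s_0|\le s_2$. Then $\{d\le L+1\}$ lies in $|s|\le s_1$. On this set $\La$ is within a factor $2$ of $\La(s_0)$, by \eqref{small}. By \eqref{edot} and \eqref{bb}, for $K$ large and $\eta$ small,
\[
|\cL\zeta|\le C(L^{-1}+\eta)\La,\qquad b_s-\cL r/r-2\sigma\le-\tfrac14\La(1+Kq).
\]
Using (T2) and Young's inequality, we get
\[
\partial_t\mathcal E\le\La(s_0)\Big(-\frac{\mathcal E}{16}+C(L^{-1}+\eta)\mathcal E^*+CL\Big[\frac f{\La\sqrt{1+Kq}}\Big]_{\rm near}^2\Big).
\]
Fix $L$ so that $C/L\le1/64$, and require $C\eta\le1/64$. Since $\mathcal E(s_0,t_0)=0$, it follows that
\[
\mathcal E\le\tfrac12\mathcal E^*+C\Big[\frac f{\La\sqrt{1+Kq}}\Big]_{\rm near}^2 .
\]

Suppose that $|s_0|\ge s_2$. Then $r\ge cs_2$ on $\{d\le L+1\}$, and all the coefficients are bounded by $C_*$. Hence $\mathcal E\le\mathcal R^2$. Taking the supremum over $s_0$ and $t$ completes the proof.
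\end{proof}

\begin{lemm}\label{inv}
The constants can be chosen so that $\mathcal M(\overline U)\subset\mathcal C$ and
\begin{equation}\label{far}
|\tilde v_\pm|\le\eta/10\qquad\text{for }|s|\ge s_2 .
\end{equation}
The map $\mathcal M$ is continuous and has precompact range.
\end{lemm}

\begin{proof}
For $j\in\{0,k\}$, put $g_\pm=\varpi^{\mp1}r^j\partial_s^jv_\pm$. Define $\tilde g_\pm$ and $\tilde N_j$ in the same way from $\tilde v_\pm$. Differentiating \eqref{map} gives $(\cL-\cT\pm\sigma_\pm)\tilde g_\pm=f_\pm$, where
\[
\sigma_\pm=2\La+\cL\log\varpi\pm j(b_s-\cL r/r),\qquad f_\pm=\varpi^{\mp1}r^j\partial_s^j(\chi_\pm\mathcal S)+e_\pm .
\]
The term $e_\pm$ collects the commutators with $\cT$ and with $\La$, and the terms that contain at least two derivatives of $b$. By (T3) and Lemma \ref{cons},
\begin{equation}\label{comm}
\|e_\pm\|_{0,s}\le C_KG(r)\tilde N_j+\mathbf 1_{j=k}\,C_K\La\sup_{s',t}\|\tilde v_\pm\|_{k-1,s'}.
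\end{equation}
For $|s|\le s_1$, \eqref{edot} and \eqref{bb} give
\[
\cL\log\varpi=K\frac{b\ep-s\dot\ep}{r^2}\ge\frac K3\La q-CK\eta\La .
\]
So $\sigma_\pm$ satisfies the hypotheses of Lemma \ref{energy} if $K$ is large and $\eta$ is small.

We now estimate $f_+$ for $|s|\le s_1$. The estimate of $f_-$ is symmetric. By \eqref{F1},
\begin{equation}\label{SS}
\mathcal S=2\La(1-\cos2\bar\theta)v_+-2\La(1+\cos2\bar\theta)v_--\bar\theta_sV+O_k(\eta\La).
\end{equation}
On the support of $\chi_+$ we have $s\ge-\ep/K$. There
\[
1-\cos2\bar\theta\le Cq,\qquad\varpi(|s|)\le C\varpi(s),\qquad\varpi^{-2}\le C\big(q+e^{-K}\big),
\]
with $C$ independent of $K$. For the last bound, note that $\varpi^{-2}\le e^2$ and $q\ge1/2$ when $s\le\ep$, while $\varpi^{-2}\le e^{-K}$ when $s\ge\ep$. When all $j$ derivatives fall on $v_\pm$, the first two terms of \eqref{SS} therefore contribute at most
\[
C\La(q+e^{-K})(|g_+|+|g_-|)\le CK^{-1/2}\La\sqrt{1+Kq}\,(|g_+|+|g_-|)
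\]
to $|f_+|$.

For the third term, we have $\varpi^{\pm1}\le\varpi(|s|)$ between $0$ and $s$. Summing over dyadic intervals and using \eqref{Gc} gives
\[
|V(s)|\le2\Big|\int_0^s\La|v|\,ds'\Big|\le C\varpi(|s|)\,r\La N_0 .
\]
Thus $\chi_+\varpi^{-1}|\bar\theta_sV|\le C\La qN_0\le CK^{-1/2}\La\sqrt{1+Kq}\,N_0$.

The last term of \eqref{SS} contributes at most $C_K\eta\La$ in local $L^2$ norm. For $j=0$ there are no other terms, and Lemma \ref{energy} together with \eqref{comm} and \eqref{small} gives
\[
\tilde N_0\le CK^{-1/2}N_0+C_K\eta(1+\tilde N_0)+C_*\sqrt\tau\,(1+\tilde N_0).
\]

For $j=k$, every remaining term contains at most $k-1$ derivatives of $v_\pm$ or $\tilde v_\pm$. This includes the terms in which a derivative falls on $V$. We use the interpolation inequality $\|f\|_{k-1,s}\le\vartheta\|f\|_{k,s}+C_\vartheta\|f\|_{0,s}$, with $\vartheta$ small in terms of $K$. This yields
\[
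\tilde N_k\le CK^{-1/2}N_k+\tfrac18(N_k+\tilde N_k)+C_K(\eta+N_0+\tilde N_0)+C_*\sqrt\tau\,(1+\tilde N_0+\tilde N_k).
\]

Fix $K$ with $CK^{-1/2}\le1/8$. Choose $M_0$ large in terms of $K$, and then $M_k$ large in terms of $K$ and $M_0$. For $\eta$ small and then $\tau$ small, the two inequalities give $\tilde N_j\le M_j\eta$. Also $|\tilde\ell-1|\le C\tau\le1/2$. The second conclusion of Lemma \ref{energy} and the Sobolev inequality give $|\tilde v_\pm|\le C_*\sqrt\tau$ for $|s|\ge s_2$, which implies \eqref{far}.

For fixed $t_0$, the triples $\mathcal M(x)$ are uniformly Lipschitz in $(s,t)$, so the range is precompact. Uniform convergence in $\mathcal C$ implies convergence in $C^2(\TT)$, uniformly in time, by interpolation. It therefore implies uniform convergence of $b$, $\mathcal S$ and $\langle\re A\rangle$. Every limit point of the images then solves the limiting problem \eqref{map}, whose solution is unique. This proves continuity.
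\end{proof}

\section{The Maximum Principle}

\begin{lemm}\label{maxp}
If $M'$ is large in terms of $M$, and $\eta$ is small, then every $x\in\overline U$ with $x=\lambda\mathcal M(x)$ for some $0<\lambda<1$ belongs to $U$.
\end{lemm}

\begin{proof}
The functions $v_\pm$ are $C^1$ in $(s,t)$. They satisfy
\begin{equation}\label{lam}
(\cL-\cT\pm2\La)v_\pm=\lambda\chi_\pm\mathcal S,\qquad v_+(t_0)=v_-(\tau)=0,
\end{equation}
and also the bound \eqref{far}. By (T1), $\cT v_\pm=O(G(r))$.

We first claim that
\begin{equation}\label{wrong}
|v_\mp|\le\eta/10\qquad\text{for }\ep\le\pm s\le s_2 .
\end{equation}
In the region $\ep\le s\le s_2$ we have $\chi_-=0$, so $\cL v_-=2\La v_-+O(\eta^2\La)$. Follow a characteristic of $\cL$ forward in time. Since $b>\dot\ep$, it stays in the region until $t=\tau$ or $s=s_2$, and there $|v_-|\le\eta/10$. If $|v_-|$ exceeded $\eta/10$ at the start, it would increase along the characteristic, which is impossible. The bound for $v_+$ follows in the same way, going backward in time.

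Suppose now that $|v|=w$ at some point with $\ep\le\pm s\le1$. We may assume that $v=w$ there, as the other case is symmetric. By \eqref{Mb} and $M'\ge2M$, we have $|s|\ne\ep$. By \eqref{far}, $|s|<s_2$. By \eqref{wrong} and the data in \eqref{lam}, we have $t>t_0$ if $s>0$, and $t<\tau$ if $s<0$. Since $v-w$ has a maximum at this point,
\begin{equation}\label{touch}
\pm\cL v\ge\pm\cL w .
\end{equation}
Adding the two equations \eqref{lam} gives
\begin{equation}\label{conv}
\pm\cL v=\lambda(\pm F)-2(1-\lambda)\La(v-2v_\mp)+O(G(r)).
\end{equation}

Put $X=t\La$. By \eqref{edot} and \eqref{bb}, we have $\cL X=\La+O(XG(r))$ and $|\cL q|\le\frac74\La q+CG(r)$. Since $XW_\pm'(X)\le1$, \eqref{small} gives
\begin{equation}\label{Lw}
\pm\cL w\ge\pm\eta\La W_\pm'(X)-\tfrac74M'\eta\La q-C\eta^2\La Y .
\end{equation}
We compare this with the two terms in \eqref{conv}.

First, \eqref{W1}, \eqref{wrong} and \eqref{Lw} give
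\begin{equation}\label{c0}
\pm\cL w+2\La(w-2v_\mp)\ge\big(-\tfrac12+\tfrac32-\tfrac25\big)\eta\La-C\eta^2\La\ge\tfrac12\eta\La .
\end{equation}

Next, \eqref{F2}, \eqref{B} and the monotonicity of the sine near zero give
\[
\pm F\le\sum_{\iota\in\{+,-\}}\int_0^\La\tfrac12\sin(2y_\iota)\,dp+CM\eta\La q+CG(r),\qquad y_\iota=\eta W_\iota(tp)-w .
\]
Since $y_\iota^2\le C(M'\eta)^2\le C\eta$, we have $\frac12\sin2y_\iota\le y_\iota+C\eta|y_\iota|$. By \eqref{W1},
\[
\int_0^\La|y_\iota|\,dp\le C\eta\La Y+M'\eta\La q .
\]
Therefore
\[
\pm F\le\eta\La\Big(\frac1X\int_0^X(W_++W_-)-2W_\pm(X)\Big)-2M'\eta\La q+CM\eta\La q+C\eta^2\La Y .
\]
Subtracting this from \eqref{Lw} and using \eqref{W2}, we obtain
\begin{equation}\label{c1}
\pm\cL w\mp F\ge(c\eta-C\eta^2)\La Y+\big(\tfrac14M'-CM\big)\eta\La q\ge\tfrac c2\eta\La Y,
\end{equation}
provided that $M'\ge4CM$ and $\eta$ is small.

Combining \eqref{conv}, \eqref{c0} and \eqref{c1} gives $\pm\cL w\mp\cL v\ge(c\eta-C\eta^2)\La Y>0$. This contradicts \eqref{touch}.
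\end{proof}

\section{Proof of Proposition \ref{main}}\label{end}

By Lemmas \ref{LS}, \ref{inv} and \ref{maxp}, $\mathcal M$ has a fixed point. Adding the two equations \eqref{map} gives $(\cL-\cT)v=F$, and we also have $\dot\ell=\ell\langle\re A\rangle$. By the definition of $F$,
\[
\theta_t+b\theta_s=\im A+\dot a_1\psi_1+\dot a_2\psi_2 .
\]
Together with the equations for $b_s$ and $\dot\ell$, this gives
\[
\partial_t(\ell e^{i\theta})=\partial_s\big(u(z)-bz_s\big)+i\ell e^{i\theta}(\dot a_1\psi_1+\dot a_2\psi_2).
\]
Integrate over $\TT$. The curve is closed at all times, so $\sum_j\dot a_j\int e^{i\theta}\psi_j\,ds=0$. The two integrals remain linearly independent over $\mathbb R$, hence $\dot a_1=\dot a_2=0$. Thus \eqref{th} holds exactly, and we have a patch solution on $[t_0,\tau]$.

The bound \eqref{Mb} and the chord-arc constant do not depend on $t_0$. On each interval $[t_1,\tau]$ with $t_1>0$, the angles are bounded in $H^k$ and Lipschitz in time, uniformly as $t_0\to0$. A diagonal subsequence converges in $C^2(\TT)$, locally uniformly in time. The limit is a solution on $(0,\tau]$ with the same bounds. In particular its boundary is locally bounded in $H^{k+1}$, and
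\[
|\theta-\bar\theta|+r|\partial_s(\theta-\bar\theta)|\le CM\eta+C\ep .
\]
Since $\bar\theta_s(0,t)=1/\ep$ and $|\bar\theta_s|\le C/\ep$, the maximal curvature is comparable to $1/\ep(t)$.

Finally, $z_t=u(z)-bz_s$ is bounded, so $z$ converges uniformly as $t\to0$ to a chord-arc curve. Away from $s=0$, the $H^k$ bound on $\theta$ is uniform and $\theta_t$ is bounded. The limiting angle is therefore locally in $H^k$ there. It lies within $M\eta$ of $0$ on $(0,1]$, and within $M\eta$ of $-\pi/2$ on $[-1,0)$. Since we may assume $M\eta<1/100$, the proof is complete. \qed

\begin{thebibliography}{99}

\bibitem{BC} H. Bahouri and J.-Y. Chemin, \emph{\'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides}, Arch. Ration. Mech. Anal. 127 (1994), 159--181.

\bibitem{BCD} H. Bahouri, J.-Y. Chemin and R. Danchin, \emph{Fourier Analysis and Nonlinear Partial Differential Equations}, Springer, 2011.

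\bibitem{BeC} A. Bertozzi and P. Constantin, \emph{Global regularity for vortex patches}, Comm. Math. Phys. 152 (1993), 19--28.

\bibitem{CCW} D. Chae, P. Constantin and J. Wu, \emph{Inviscid models generalizing the two-dimensional Euler and the surface quasi-geostrophic equations}, Arch. Ration. Mech. Anal. 202 (2011), 35--62.

\bibitem{Ch} J.-Y. Chemin, \emph{Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels}, Ann. Sci. \'Ecole Norm. Sup. 26 (1993), 517--542.

\bibitem{CFMR} D. C\'ordoba, M. Fontelos, A. Mancho and J. Rodrigo, \emph{Evidence of singularities for a family of contour dynamics equations}, Proc. Natl. Acad. Sci. USA 102 (2005), 5949--5952.

\bibitem{DKSV} M. Dabkowski, A. Kiselev, L. Silvestre and V. Vicol, \emph{Global well-posedness of slightly supercritical active scalar equations}, Anal. PDE 7 (2014), 43--72.

\bibitem{De} S. Denisov, \emph{The sharp corner formation in 2D Euler dynamics of patches: infinite double exponential rate of merging}, Arch. Ration. Mech. Anal. 215 (2015), 675--705.

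\bibitem{E} T. M. Elgindi, \emph{Osgood's lemma and some results for the slightly supercritical 2D Euler equations for incompressible flow}, Arch. Ration. Mech. Anal. 211 (2014), 965--990; arXiv:1308.1155.

\bibitem{GP} F. Gancedo and N. Patel, \emph{On the local existence and blow-up for generalized SQG patches}, Ann. PDE 7 (2021).

\bibitem{GSP} J. G\'omez-Serrano and M. Pasquariello, \emph{Self-similar solutions for the gSQG patch equations}, arXiv:2610.32857.

\bibitem{GD} A. Granas and J. Dugundji, \emph{Fixed Point Theory}, Springer, 2003.

\bibitem{HLS} T. Y. Hou, J. Lowengrub and M. Shelley, \emph{Removing the stiffness from interfacial flows with surface tension}, J. Comput. Phys. 114 (1994), 312--338.

\bibitem{JZ} J. Jeon and A. Zlato\v s, \emph{Well-posedness and finite time singularity for touching g-SQG patches on the plane}, preprint, 2025.

\bibitem{KL} A. Kiselev and X. Luo, \emph{The $\alpha$-SQG patch problem is illposed in $C^{2,\beta}$ and $W^{2,p}$}, Comm. Pure Appl. Math. 78 (2025), 742--820.

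\bibitem{KRYZ} A. Kiselev, L. Ryzhik, Y. Yao and A. Zlato\v s, \emph{Finite time singularity for the modified SQG patch equation}, Ann. of Math. 184 (2016), 909--948.

\bibitem{KS} A. Kiselev and V. \v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. 180 (2014), 1205--1220.

\bibitem{MTXX} Q. Miao, C. Tan, L. Xue and Z. Xue, \emph{Local regularity and finite-time singularity for a class of generalized SQG patches on the half-plane}, arXiv:2410.19273.

\bibitem{SD} R. K. Scott and D. G. Dritschel, \emph{Scale-invariant singularity of the surface quasigeostrophic patch}, J. Fluid Mech. 863 (2019), R2.

\bibitem{TXX} C. Tan, L. Xue and Z. Xue, \emph{A revisit of patch solutions for the 2D Loglog-Euler type equation}, arXiv:2510.18759.

\end{thebibliography}
\end{document}
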